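\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{The harmonic volume of real curves and a question of Clemens}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a real curve of genus three is hyperelliptic if and only if its
Ceresa cycle has zero image in the primitive intermediate jacobian. We prove the
same in every genus for real curves with the maximal number of ovals. In
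particular the Ceresa cycle of a smooth plane quartic defined over $\Q$, which can
be torsion, is never zero in the integral Chow group. For these curves this
settles the integral form of a question of Clemens.
\end{abstract}

\maketitle
\addtocounter{section}{-1}
\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\geq 3$. A divisor class
$e$ of degree one defines a copy $C_e$ of $C$ in the jacobian $JC$. If $C_e^-$ is
its image under $-1$, the \emph{Ceresa cycle} $C_e-C_e^-$ is homologous to zero.
Its Abel-Jacobi image $\nu(C)$ in the primitive intermediate jacobian does not
depend on $e$. B.~Harris (\cite{HB}) showed that $\nu(C)$ is twice the
\emph{harmonic volume} of $C$, and M.~Pulte (\cite{P}) related it to the mixed
Hodge structure on the fundamental group. For a hyperelliptic curve and a
Weierstra{\ss} point $e$ the cycle is zero, whereas G.~Ceresa (\cite{Ce}) proved
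that for a very general curve it is not algebraically trivial.

A question of H.~Clemens (\cite{Ha}, Question 8.5) asks whether triviality of this
cycle characterizes hyperelliptic curves. It is discussed for algebraic
equivalence in genus three in \cite{BLLS}, and for rational equivalence with
integer coefficients in \cite{SS}, 1.3. The corresponding problem for the zeros of
$\nu$ is recorded in \cite{T}. With rational coefficients the answer is negative.
Non-hyperelliptic curves with torsion Ceresa class were found in \cite{BLLS},
\cite{Be}, \cite{QZ} and \cite{LS}, and H.~Deng (\cite{D}) has recently
constructed a two-parameter family of plane quartics on which $\nu$ is torsion.

With integer coefficients, to our knowledge, neither a proof nor a counterexample
is known, even in genus three. J.~Ellenberg, A.~Logan and P.~Srinivasan
(\cite{ELS}) gave an algorithm which often certifies that the cycle of a given
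curve over a number field has infinite order. The work closest to ours is that of
A.~Shnidman and N.~Sweeting (\cite{SS}). Their criterion also detects nonzero
torsion classes, but it requires a place of sufficiently bad reduction.

In this paper we use a real place instead. The main result (Th.~\ref{main}) is the
equivalence
$$\nu(C)=0\quad\Longleftrightarrow\quad C\ \text{is hyperelliptic}$$
for all real curves of genus three, and for all real curves of genus $g$ with
$g+1$ ovals (M-curves). So the question for rational equivalence has a positive
answer for every curve of genus three over $\Q$, or over a number field with a
real embedding. For the curves of Th.~\ref{main} whose Hodge group is $Sp_{2g}$ we
obtain the same answer for algebraic equivalence. We do not settle the question
for arbitrary complex curves.

The coordinates of $\nu(C)$ are real numbers modulo $\Z$. In both cases complex
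conjugation singles out coordinates which can be bounded so sharply that they are
integers only in a degenerate situation. For a real quartic such a coordinate is
the volume of one of the two parts into which the surface $\{x-\bar x\}$ cuts a
three-torus of volume one. For an M-curve the bounds turn the congruence
$\nu(C)=0$ into the exact vanishing of $g-2$ iterated integrals along one oval,
and from this we construct a function of degree two.

\

Section 1 contains the definition of $\nu(C)$ and the properties of the harmonic
volume that we need. In section 2 we fix the notation for real curves, state
Theorem \ref{main} and deduce its corollaries. Section 3 treats genus three.
M-curves occupy the next two sections. In section 4 we prove the two bounds, one
of them by means of spanning forests. In section 5 we construct the map to
$\mathbf{P}^1$, using the method of Novikov and Sretensky for the inverse problem
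of potential theory. Some complements are collected in section 6.

\section{The Ceresa class and the harmonic volume}

The material of this section is due to Harris (\cite{HB}). We include the short
proofs because factors of two matter in what follows.

\subsection{The Abel-Jacobi map}
Set $H:=H^1(C,\Z)$. We regard an element of $H$ as a real harmonic form on $C$, as
a translation invariant form on $JC$, or as a character $JC\to\R/\Z$. Write
$a\cdot b:=\int_Ca\wedge b$. As a real torus, the intermediate jacobian of
1-cycles on $JC$ is $Hom(\wedge^3H,\R/\Z)$, and the Abel-Jacobi image of a cycle
$Z=\pa\Gamma$ is
$$AJ(Z):\ \phi\mapsto\int_\Gamma\phi\mod\Z .$$
It vanishes if $Z$ is rationally equivalent to zero. The primitive cohomology
$P\subset\wedge^3H$ is the kernel of the surjection
$$\kappa:\wedge^3H\to H,\qquad
a\wedge b\wedge c\mapsto(b\cdot c)a+(c\cdot a)b+(a\cdot b)c .$$

\begin{lem}\label{transl}
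For $t\in JC$ and $\phi\in\wedge^3H$ we have
$$AJ\big((C_e+t)-C_e\big)(\phi)=\kappa(\phi)(t).$$
\end{lem}
\begin{proof}
Lift $t$ to $\tilde t\in H_1(C,\R)$ and use the chain $[0,1]\times C\to JC$,
$(s,x)\mapsto x-e+s\tilde t$. A form $a\in H$ pulls back to $a+a(\tilde t)ds$, and
the formula follows by multiplying three such forms.
\end{proof}

Hence the restriction $\nu(C):=AJ(C_e-C_e^-)_{|P}$ is independent of $e$. If $C$
is hyperelliptic, then
\begin{equation}\label{hyp}
C_e^-=C_e+(2e-g^1_2),
\end{equation}
and so $\nu(C)=0$.

\subsection{Basic properties of the harmonic volume}
We call a triple $(a,b,c)$ in $H$ \emph{isotropic} if
$a\cdot b=b\cdot c=c\cdot a=0$. For such a triple the map
$$f:C\longrightarrow T^3:=\R^3/\Z^3,\qquad x\mapsto\int_{x_0}^x(a,b,c)$$
is zero on $H_2$, so $f_*C=\pa B$ for a 3-chain $B$. The harmonic volume is
$$I(a,b,c):=\int_Bdt_1\wedge dt_2\wedge dt_3\ \in\R/\Z .$$
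It depends neither on $B$ nor on $x_0$.

\begin{lem}\label{basic}
Let $(a,b,c)$ be isotropic.
\begin{enumerate}
\item $\nu(C)(a\wedge b\wedge c)=2I(a,b,c)$.
\item Transforming the triple by an integer matrix $M$ multiplies $I$ by $\det M$.
\item If $(a',b,c)$ is also isotropic, then
$$I(a+a',b,c)=I(a,b,c)+I(a',b,c).$$
\item If $\s$ is an antiholomorphic automorphism of $C$, then
$$I(\s^*a,\s^*b,\s^*c)=-I(a,b,c).$$
\end{enumerate}
\end{lem}
\begin{proof}
The characters $a,b,c$ define a homomorphism $JC\to T^3$. For $e=x_0$ it sends the
Ceresa cycle to the boundary of $B-(-1)_*B$. Since $-1$ reverses the orientation
of $T^3$, this gives (1). For (2) compose $f$ with the endomorphism $M$ of $T^3$,
and for (4) use $(f\circ\s)_*C=-f_*C$.

For (3) consider the map $\tilde f:C\to T^4$ defined by $a,a',b,c$. If $S$ is the
2-torus of the first two coordinates, then $\tilde f_*C-(a\cdot a')S=\pa\tilde B$
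for some chain $\tilde B$. Each of the three relevant homomorphisms $T^4\to T^3$
maps $S$ into a circle. So the three volumes are the integrals over $\tilde B$ of
the pullbacks of the volume form, and one of these pullbacks is the sum of the
other two.
\end{proof}

\section{Real curves}

A \emph{real curve} is a curve $C$ together with an antiholomorphic involution
$\s$. The fixed locus $C(\R)$ is a union of at most $g+1$ circles, the ovals, and
it may be empty. For the classical facts used here we refer to \cite{GH}.

\subsection{The action on cohomology}
For $a\in H$ write $\bar a:=\s^*a$, so that $\bar a\cdot\bar b=-a\cdot b$. Set
$$H^-:=\{a\in H:\ \bar a=-a\},\qquad L:=\{a-\bar a:\ a\in H\}.$$
Then $H^-$ is a primitive isotropic sublattice of rank $g$, and
$2H^-\subset L\subset H^-$. A holomorphic form $\om$ is \emph{real} if $\s^*\om$
is its complex conjugate. The real forms span $H^0(C,K_C)$ over $\C$, and their
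imaginary parts make up $H^-\otimes\R$.

\subsection{M-curves}\label{M}
Suppose that there are $g+1$ ovals $c_0,\dots,c_g$, numbered in any way. Then
$C-C(\R)$ has two components. Let $\Om^\circ$ be one of them and $\Om$ its
closure. It is a surface of genus zero, and we orient the ovals as its boundary.
If $\gamma_k$ is an arc in $\Om$ from $c_0$ to $c_k$, the cycles $c_k$ and
$\gamma_k-\s\gamma_k$ $(1\leq k\leq g)$ form a basis of $H_1(C,\Z)$. Define
holomorphic forms $\om_1,\dots,\om_g$ by
$$\int_{c_k}\om_j=-\delta_{jk}\quad(1\leq k\leq g),\qquad
\text{so that}\quad\int_{c_0}\om_j=1 .$$

\begin{lem}\label{forms}
The forms $\om_j$ are real, and $\re\om_j\in H$. Each $\om_j$ is positive along
$c_0$, and $\om_1-\om_2$ has exactly two zeros on $c_0$, both simple.
\end{lem}
\begin{proof}
The form $\overline{\s^*\om_j}$ has the same periods on the ovals as $\om_j$, so
$\om_j$ is real. Then $\re\om_j$ is $\s$-invariant and has period zero on
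$\gamma_k-\s\gamma_k$. Hence it is integral. A nonzero real form with period zero
on an oval changes sign at least twice there. Each of $\om_j$ and $\om_1-\om_2$
has period zero on $g-1$ ovals, and this accounts for all of its $2g-2$ zeros.
\end{proof}

Let $\om$ and $\om'$ be holomorphic forms with period zero on $c_0$, and let $F$
be a primitive of $\om$ on $c_0$. Their iterated integral is
$\int_{c_0}\om\om':=\int_{c_0}F\om'$, and it does not depend on the choice of $F$.
We set
\begin{equation}\label{Ak}
A_k:=\int_{c_0}(\om_1-\om_2)(\om_1-\om_k)\ \in\R\qquad(3\leq k\leq g).
\end{equation}

\subsection{Main result}

\begin{thm}\label{main}
Let $C$ be a real curve of genus three, or an M-curve of genus $g\geq3$. Then
$\nu(C)=0$ if and only if $C$ is hyperelliptic. For an M-curve these conditions
are also equivalent to
$$A_3=\dots=A_g=0 .$$
\end{thm}

\begin{cor}\label{chow}
Let $C$ be as in Th.~\ref{main}, or let $C$ be a curve of genus three defined over
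a number field with a real embedding. Then $C_e-C_e^-$ is zero in $CH_1(JC)$ if
and only if $C$ is hyperelliptic and $2e=g^1_2$.
\end{cor}
\begin{proof}
Both conditions are invariant under automorphisms of the field $\C$, so we may
assume that $C$ is as in the theorem. If the cycle is zero, then $\nu(C)=0$ and
$C$ is hyperelliptic. By (\ref{hyp}), Lemma \ref{transl} and the surjectivity of
$\kappa$, every character of $JC$ vanishes on $2e-g^1_2$. The converse follows
from (\ref{hyp}).
\end{proof}

\begin{cor}\label{alg}
Let $C$ be as in Th.~\ref{main}, and assume that the Hodge group of $JC$ is
$Sp_{2g}$. Then $C_e$ is algebraically equivalent to $C_e^-$ if and only if $C$ is
hyperelliptic.
\end{cor}
\begin{proof}
An algebraically trivial cycle has the form $\Gamma_*D$, where $D$ is a divisor of
degree zero on a smooth projective curve $X$ and $\Gamma$ is a correspondence. We
have $AJ(\Gamma_*D)(\phi)=AJ(D)(\Gamma^*\phi)$. The Hodge structure $P\otimes\Q$
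is irreducible and contains $H^{3,0}(JC)$. So $\Gamma^*:P\to H^1(X,\Z)(-1)$ is
zero. Thus algebraic triviality implies $\nu(C)=0$. The converse follows from
(\ref{hyp}).
\end{proof}

In genus three the hypothesis of Cor.~\ref{alg} holds whenever $End(JC)=\Z$ (see
\cite{MZ}).

\section{Real plane quartics and proof of \ref{main} in genus three}

In this section $C$ is a real curve of genus three. We fix a basis $w_1,w_2,w_3$
of $L$ and set
$$v(C):=I(w_1,w_2,w_3).$$
We first show that $v(C)$ itself, and not just $2v(C)$, is a value of $\nu(C)$.
Then we show that it is not zero when $C$ is a quartic.

\subsection{The volume $v(C)$ and the Ceresa class}

\begin{prop}\label{value}
The element $v(C)$ is an integral linear combination of values of $2I$ on
isotropic triples. In particular $\nu(C)=0$ implies $v(C)=0$.
\end{prop}
\begin{proof}
Let $b_1,b_2,b_3$ be a basis of $H^-$ and let $d:=[H^-:L]$. By Lemma
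\ref{basic}(2) we have $v(C)=\pm d\,I(b_1,b_2,b_3)$. So we may assume that $d$ is
odd.

Complete the $b_j$ to a symplectic basis of $H$, with $a_i\cdot b_j=\delta_{ij}$
and $a_i\cdot a_j=0$, and write $a_i-\bar a_i=\sum_jm_{ij}b_j$. The matrix
$m_{ij}=-a_j\cdot\bar a_i$ is symmetric. Its rows generate $L$ modulo $2H^-$, so
it is invertible modulo 2. Since an alternating matrix of odd size is singular,
some diagonal entry is odd, say $m_{11}$.

The triples $(a_1,b_2,b_3)$ and $(\bar a_1,b_2,b_3)$ are isotropic. Lemma
\ref{basic}(2) and (4) give
$$I(\bar a_1,b_2,b_3)=I(\bar a_1,\bar b_2,\bar b_3)=-I(a_1,b_2,b_3).$$
Therefore, by Lemma \ref{basic}(2) and (3),
$$m_{11}\,I(b_1,b_2,b_3)=I(a_1-\bar a_1,b_2,b_3)=2I(a_1,b_2,b_3).$$
As $m_{11}$ is odd, $I(b_1,b_2,b_3)$ is an integral combination of
$2I(a_1,b_2,b_3)$ and $2I(b_1,b_2,b_3)$.
\end{proof}

\subsection{The surface in the three-torus}
Choose the base point $x_0$ in $C(\R)$ if this set is not empty. Let
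$f:C\to T^3$ be the map defined by $(w_1,w_2,w_3)$, and set $C^\circ:=C-C(\R)$.

\begin{lem}\label{emb}
Suppose that $C$ is not hyperelliptic. Then $f(x)=f(y)$ if and only if $x=y$ or
both points are in $C(\R)$. Moreover $f$ is an immersion on $C^\circ$.
\end{lem}
\begin{proof}
Let $\gamma$ be a path from $y$ to $x$. The equality $f(x)=f(y)$ means that
$$\int_\gamma(a-\bar a)=\int_{\gamma-\s\gamma}a$$
is an integer for every $a\in H$. By Abel's theorem this holds exactly when the
divisors $x+\s y$ and $y+\s x$ are linearly equivalent. As $C$ has no $g^1_2$,
they are then equal. This means that $x=y$, or that $x=\s x$ and $y=\s y$.

Suppose that $df$ kills a nonzero real tangent vector $\xi$ at $x$. Then
$\im\om(\xi)=0$ for every real holomorphic form $\om$. So the canonical image of
$x$ is a real point of the plane, and it coincides with the image of $\s x$. The
canonical map is injective, hence $x=\s x$.
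\end{proof}

\begin{prop}\label{nonzero}
If $C$ is not hyperelliptic, then $v(C)\neq0$.
\end{prop}
\begin{proof}
Write $\Sigma:=f(C)$ and $f_*C=\pa B$. Let $n(t)$ be the algebraic number of times
that $B$ covers the point $t$. This is a locally constant integer valued function
on $T^3-\Sigma$, and
$$v(C)=\int_{T^3}n(t)\,dt\mod\Z .$$
Let $x\in C^\circ$. By Lemma \ref{emb} and the compactness of $C$, near $f(x)$ the
set $\Sigma$ is a smooth surface covered once by $f$. Hence $n$ takes two
consecutive values $n_0(x)$ and $n_0(x)+1$ on its two sides. The function $n_0$ is
locally constant on $C^\circ$.

We claim that $n_0$ is constant. This is clear if $C(\R)$ is empty. Otherwise
$x_0$ is real and $f\circ\s=-f$. Then the chain $-(-1)_*B$ also has boundary
$f_*C$, and it covers $t$ exactly $n(-t)$ times. So $n(t)-n(-t)$ is constant, and
being odd it is zero. This gives $n_0(\s x)=n_0(x)$. Since $C^\circ/\s$ is
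connected, the claim follows.

Now $\Sigma\subset f(C^\circ)\cup\{0\}$, and $T^3-\{0\}$ is connected. So every
component of $T^3-\Sigma$ has a boundary point in $f(C^\circ)$. Thus $n$ takes
only the values $n_0$ and $n_0+1$, each on a nonempty open set. We conclude that
$$n_0<\int_{T^3}n(t)\,dt<n_0+1 .$$
\end{proof}

\begin{proof}[Proof of the first assertion of Th.~\ref{main} in genus three]
If $\nu(C)=0$, then $v(C)=0$ by Prop.~\ref{value}. So $C$ is hyperelliptic by
Prop.~\ref{nonzero}. The converse follows from (\ref{hyp}).
\end{proof}

\section{The harmonic volume of an M-curve}

In this section and the next $C$ is an M-curve, with the notation of \ref{M}. Here
we compute two kinds of values of $I$ and bound them. The outcome is that
$\nu(C)=0$ forces the real numbers $A_k$ to vanish.

\subsection{Harmonic measures}
For $0\leq j\leq g$ let $u_j$ be the harmonic function on $\Om$ which equals $1$
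on $c_j$ and $0$ on the other ovals. By the reflection principle $u_j/2$ extends
to a harmonic map $C\to\R/\Z$ which is odd under $\s$. Let $\beta_j\in H^-$ be its
differential. For $1\leq k<l\leq g$ set
$$V_{kl}:=\int_\Om u_0\,du_k\wedge du_l .$$

\begin{lem}\label{vol}
We have $I(\beta_0,\beta_k,\beta_l)=V_{kl}/4$.
\end{lem}
\begin{proof}
The map $\frac12(u_0,u_k,u_l):\Om\to\R^3$ is constant on each oval. So it defines
a 2-cycle, and by Stokes' theorem this cycle bounds a chain $B$ of volume
$V_{kl}/8$. The image of $C$ in $T^3$ bounds the projection of $B-(-1)_*B$.
\end{proof}

\begin{prop}\label{third}
We have $|V_{kl}|\leq1/3$.
\end{prop}

We prove this by discretization. The averaging formula (\ref{average}) below is
classical. It extends to minors a theorem of Jacobi on least squares, and for
graphs it is a form of the all minors matrix tree theorem (\cite{Ch}; compare
\cite{Fo}).

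\begin{proof}
By Koebe's theorem we may assume that $\Om$ is a plane domain bounded by circles,
with the unit circle $c_0$ as outer boundary. Let $\Delta_0,\dots,\Delta_g$ be the
complementary closed discs in the Riemann sphere. Extend $u:=(u_0,u_k,u_l)$ by
constants to these discs. Its values on $\Delta_0,\Delta_k,\Delta_l$ are the
standard basis vectors $e_1,e_2,e_3$, and it is zero on the other discs. For a
bounded map $U:S^2\to\R^3$ with finite Dirichlet integral $\mathcal E(U)$ put
$$V(U):=\int_{S^2}U_1\,dU_2\wedge dU_3 ,$$
so that $V(u)=V_{kl}$.

\emph{Step 1: approximation.} Cut $[-2,2]^2$ into squares of side $1/N$, and cut
each square along a diagonal. Joining the boundary vertices to $\infty$ we get a
triangulation of the sphere. Let $R_j$ be the set of vertices of the triangles
which meet $\Delta_j$. Each $R_j$ spans a connected subgraph, and for large $N$
these sets are disjoint. We call the remaining vertices \emph{free}. A continuous
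map $U:S^2\to\R^3$ is \emph{admissible} if it is affine on each triangle of the
square, constant outside the square, and equal to $u(\Delta_j)$ on $R_j$ for all
$j$. Let $U_N$ minimize $\mathcal E$ among admissible maps.

The map $U_N$ agrees with $u$ on the discs, and $u$ is harmonic on $\Om$. Hence
$$\mathcal E(U_N-u)=\mathcal E(U_N)-\mathcal E(u).$$
We can approximate $u$ in the Dirichlet norm by smooth maps equal to $u(\Delta_j)$
near each $\Delta_j$. The piecewise affine interpolants of such a map converge to
it in the same norm, and they are admissible for large $N$. Therefore
$\limsup\mathcal E(U_N)\leq\mathcal E(u)$, and $U_N\to u$ in the Sobolev space
$W^{1,2}$.

\emph{Step 2: averaging.} For an admissible map, $\mathcal E(U)$ is the sum of
$|U(p)-U(q)|^2$ over the horizontal and vertical edges $pq$. Let $X$ be the matrix
whose rows are the values of $U$ at the free vertices. Then
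$\mathcal E(U)=\|MX-Y\|^2$, where $M$ is the signed incidence matrix between these
edges and the free vertices, and $Y$ is a fixed matrix. The columns of $M$ are
independent, so the minimum is attained at $X=({}^tMM)^{-1}\,{}^tMY$.

Let $\Phi$ run over the sets of edges for which the corresponding rows of $M$ form
an invertible square matrix $M_\Phi$. Put
$$X^\Phi:=M_\Phi^{-1}Y_\Phi,\qquad
p_\Phi:=\frac{(\det M_\Phi)^2}{\det({}^tMM)},$$
and let $U^\Phi$ be the admissible map given by $X^\Phi$. Consider the minor of
$X$ with rows $S$ and columns $T$. Let $M'$ be obtained from $M$ by replacing the
columns $S$ with the columns $T$ of $Y$. The minor equals
$\det({}^tMM')/\det({}^tMM)$, while the same minor of $X^\Phi$ equals
$\det M'_\Phi/\det M_\Phi$. By the Cauchy-Binet formula, $\sum p_\Phi=1$ and every
minor of $X$ is the average, with weights $p_\Phi$, of the same minor of the
$X^\Phi$.

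For an admissible map, $V(U)$ is the volume of the cone from the origin over the
polyhedral cycle $U(S^2)$. That is,
\begin{equation}\label{cone}
V(U)=\frac16\sum_{pqr}\det\big(U(p),U(q),U(r)\big),
\end{equation}
the sum being over the positively oriented triangles. This is an affine function
of the minors of $X$. Thus
\begin{equation}\label{average}
U_N=\sum_\Phi p_\Phi U^\Phi,\qquad V(U_N)=\sum_\Phi p_\Phi V(U^\Phi).
\end{equation}

\emph{Step 3: planarity.} The map $U^\Phi$ is constant along the edges of $\Phi$.
Every free vertex is joined in $\Phi$ to one of the $R_j$, since otherwise the
characteristic function of its component would be in the kernel of $M_\Phi$. So on
vertices $U^\Phi$ takes only the values $0,e_1,e_2,e_3$, and for each $i$ the
vertices with value $e_i$ span a connected subgraph.

A triangle contributes to (\ref{cone}) only if its vertices carry the three values
$e_1,e_2,e_3$, and then it contributes $\pm1/6$. Suppose that there were three
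such triangles. Insert a new vertex in each of them, join it to the three corners,
and contract the three connected subgraphs. This exhibits $K_{3,3}$ as a minor of
a planar graph, which is impossible. Hence $|V(U^\Phi)|\leq1/3$.

By (\ref{average}) the maps $U_N$ are uniformly bounded and $|V(U_N)|\leq1/3$.
Along a subsequence $U_N\to u$ almost everywhere, and $dU_N\to du$ in $L^2$. So
$V(U_N)\to V(u)$ along this subsequence.
\end{proof}

\subsection{Iterated integrals along an oval}

\begin{lem}\label{cut}
Let $\om,\om'$ be integral linear combinations of the $\om_j$ with period zero on
$c_0$, and put $a:=\re\om$, $a':=\re\om'$. Then $(\beta_0,a,a')$ is isotropic and
$$I(\beta_0,a,a')=\int_\Om u_0\,a\wedge a'-\int_{c_0}\om\om' .$$
The first term on the right is a real linear combination of the $V_{kl}$.
\end{lem}
\begin{proof}
The forms $a$ and $a'$ are $\s$-invariant, so $a\cdot a'=0$. Also
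$\beta_0\cdot a=\int_\Om du_0\wedge a=\int_{c_0}a=0$, and likewise for $a'$.

Cut $C$ along $c_0$. The map to $T^3$ defined by the triple lifts to a map
$(t,x,x')$ from the cut surface to $[-\frac12,\frac12]\times T^2$, where $t=u_0/2$
on $\Om$ and $t$ is odd under $\s$. The resulting 2-chain $Z$ has boundary
$\{\frac12\}\times\gamma-\{-\frac12\}\times\gamma$, with $\gamma:=(x,x')(c_0)$.
The loop $\gamma$ lifts to $\R^2$, so it bounds a chain $E$ of area
$\int_\gamma x\,dx'=\int_{c_0}\om\om'$. The cycle
$$Z':=Z-\{\tfrac12\}\times E+\{-\tfrac12\}\times E$$
has the same image in $T^3$ as $C$. It is a boundary in
$[-\frac12,\frac12]\times T^2$, because $\int_{Z'}dx\wedge dx'=a\cdot a'=0$. By
Stokes' theorem the volume which it bounds is
$$\int_{Z'}t\,dx\wedge dx'
=2\int_\Om\frac{u_0}{2}\,a\wedge a'-\int_Edx\wedge dx' .$$
This is the stated formula.

From $\om\wedge\om'=0$ we get $a\wedge a'=\im\om\wedge\im\om'$. The form $\im\om$
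vanishes along the ovals. So on the planar surface $\Om$ it is the differential of
a harmonic function which is constant on each oval. It is therefore a linear
combination of $du_1,\dots,du_g$. The same holds for $\im\om'$, and the last
assertion follows.
\end{proof}

\begin{lem}\label{half}
We have $|A_k|<1/2$.
\end{lem}
\begin{proof}
Parametrize $c_0$ by $[0,1]$. By Lemma \ref{forms} each $\om_j$ is a probability
measure with positive density on this interval. Let $X_j$ be independent random
points with these laws, and put
$$p_{ij}:=\operatorname{Prob}(X_i<X_j)=\int_0^1\Big(\int_0^s\om_i\Big)\,\om_j(s)
\qquad(i\neq j).$$
Then $p_{ij}+p_{ji}=1$, and the same integral with $i=j$ equals $1/2$. Expanding
(\ref{Ak}) we find
$$A_k=\tfrac12-p_{1k}-p_{21}+p_{2k}=p_{12}+p_{2k}+p_{k1}-\tfrac32 .$$
Almost surely either one or two of the inequalities $X_1<X_2$, $X_2<X_k$,
$X_k<X_1$ hold, and both cases have positive probability. Hence
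$1<p_{12}+p_{2k}+p_{k1}<2$.
\end{proof}

\begin{cor}\label{exact}
If $\nu(C)=0$, then $A_3=\dots=A_g=0$.
\end{cor}
\begin{proof}
By Lemmas \ref{basic}(1) and \ref{vol}, each $V_{kl}/2$ is an integer. So
$V_{kl}=0$ by Prop.~\ref{third}. Now Lemma \ref{cut} shows that $2A_k$ is an
integer, and it is zero by Lemma \ref{half}.
\end{proof}

\section{The hyperelliptic map and proof of \ref{main} for M-curves}

In this section we assume that $A_3=\dots=A_g=0$. We first map $\Om$ conformally
into a Jordan domain $D$, in such a way that $c_1,\dots,c_g$ go to the real axis.
Then we show that $D$ is symmetric with respect to this axis.

\subsection{A conformal map}
Set $\om:=\om_1-\om_2$. Let $F$ be the primitive of $\om$ on $c_0$ normalized by
$\int_{c_0}F\om_1=0$. We have $\int_{c_0}F\om=0$ since $F\om=d(F^2/2)$, and
$\int_{c_0}F(\om_1-\om_k)=A_k=0$ for $k\geq3$. Hence
\begin{equation}\label{orth}
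\int_{c_0}F\eta=0\qquad\text{for every }\eta\in H^0(C,K_C).
\end{equation}
By Lemma \ref{forms}, $F$ increases strictly from its minimum $y_-$ to its maximum
$y_+$ along one arc of $c_0$, and it decreases strictly along the complementary
arc. Since $\om_1$ is positive on $c_0$, we have $y_-<0<y_+$.

\begin{lem}\label{h}
There is a holomorphic function $h$ on a neighborhood of $\Om$ such that
$\im h=F$ on $c_0$ and $\im h=0$ on $c_1,\dots,c_g$.
\end{lem}
\begin{proof}
Let $v$ be the harmonic function on $\Om$ with these boundary values. As they are
real analytic, $v$ extends harmonically across the boundary. Green's formula gives
$$\int_{c_j}*dv=\int_{\pa\Om}u_j*dv=\int_{\pa\Om}v*du_j=\int_{c_0}F*du_j .$$
Along $c_0$ the form $*du_j$ coincides with the holomorphic form
$-2i(\beta_j+i*\beta_j)$ of $C$. So the last integral is zero by (\ref{orth}). The
ovals generate $H_1(\Om,\Z)$, and therefore $v$ has a single valued conjugate.
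\end{proof}

The curve $h(c_0)$ is the union of two graphs over $[y_-,y_+]$. We write $x=r(y)$
for the image of the arc on which $F$ increases, and $x=l(y)$ for the other one.
Set
$$D:=\{x+iy:\ y_-<y<y_+,\ l(y)<x<r(y)\}.$$

\begin{lem}\label{univ}
The function $h$ maps $\Om^\circ$ injectively into $D$. We have $l<r$ on
$(y_-,y_+)$, and $\pa D=h(c_0)$ is a nonsingular real analytic Jordan curve.
\end{lem}
\begin{proof}
Let $\zeta=x+iy$ be outside the nowhere dense set $h(\pa\Om)$. For $j\geq1$ the
loop $h(c_j)$ lies in $\R$, so it does not wind around $\zeta$. By the argument
principle the number of preimages of $\zeta$ in $\Om$ is the winding number of
$h(c_0)$. This number is $1$ if $l(y)<x<r(y)$, it is $-1$ if $r(y)<x<l(y)$, and it
is $0$ otherwise.

It follows that $l\leq r$. Since $h$ is open, it also follows that $h$ is
injective on $\Om^\circ$, and that $h(\Om^\circ)$ lies in the interior of the
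closed set $\{l(y)\leq x\leq r(y)\}$. This interior is $D$. On the connected set
$\Om^\circ$ the function $\im h$ takes every value in $(y_-,y_+)$, so $l<r$ there.
Thus $h$ is injective on $c_0$.

It remains to see that $dh\neq0$ on $c_0$. This is clear where $dF\neq0$. At the
two other points $\im h$ attains its maximum or its minimum on $\Om$, and Hopf's
lemma shows that its normal derivative is not zero.
\end{proof}

\subsection{A quadrature identity}

\begin{lem}\label{quad}
Let $\psi$ be a bounded harmonic function on $D$ which extends continuously to the
complement of a finite set in $\overline D$. If $\psi$ vanishes on $D\cap\R$, then
$$\int_{\pa D}\psi\,dy=0 .$$
\end{lem}
\begin{proof}
Let $\Psi$ be holomorphic on $D$ and continuous on $\overline D$. By Cauchy's
theorem $\int_{\pa\Om}(\Psi\circ h)\,\om=0$. The form $\om$ is real along the
ovals, and $\om=h^*dy$ along $c_0$. So $\chi:=\re\Psi$ satisfies
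\begin{equation}\label{qi}
\int_{\pa D}\chi\,dy=-\sum_{j=1}^g\int_{c_j}(\chi\circ h)\,\om .
\end{equation}
Let $\varphi$ be a conformal map of $D$ onto the unit disc. It extends to a
homeomorphism of the closures. Apply (\ref{qi}) to
$\chi(\zeta)=\psi(\varphi^{-1}(\rho\,\varphi(\zeta)))$ and let $\rho$ increase to
$1$. For $j\geq1$ the function $h_{|c_j}$ is analytic and not constant, with
values in $[l(0),r(0)]$. So it maps all but finitely many points into $D\cap\R$.
By dominated convergence the right hand side tends to zero, and the left hand side
tends to $\int_{\pa D}\psi\,dy$.
\end{proof}

\subsection{Symmetry}
The next proof follows the method of Novikov (\cite{N}), in the form given by
Sretensky for domains which are convex in one direction (see \cite{I}, Ch.~3).

\begin{prop}\label{sym}
The domain $D$ is invariant under complex conjugation.
\end{prop}
\begin{proof}
Let $D^*$ be the mirror image of $D$, and suppose that $D\neq D^*$. Then the
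analytic curves $\pa D$ and $\pa D^*$ meet in finitely many points. Let $E$ be the
finite set formed by these points and by the highest and lowest points of the two
curves. Every other point of $\pa D\cup\pa D^*$ is the left or the right endpoint
of a horizontal section of exactly one of the two domains. Define
$$s:=\begin{cases}
+1&\text{at right endpoints for $D$ and left endpoints for $D^*$,}\\
-1&\text{at left endpoints for $D$ and right endpoints for $D^*$,}
\end{cases}$$
and put $s=0$ on $E$. Then $s(\bar\zeta)=-s(\zeta)$.

The open set $W:=D\cup D^*$ is connected, because both domains contain
$(l(0),r(0))$. Let $\psi$ be the Perron solution of the Dirichlet problem on $W$
with boundary values $s$. Near a point of $\pa W-E$ the boundary is a smooth arc
on which $s$ is constant, so $\psi$ takes its boundary value continuously there.
The function $\psi$ is odd under conjugation. Hence it vanishes on $W\cap\R$, and
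the maximum principle gives $|\psi|<1$ on $W$.

Lemma \ref{quad} gives $\int_{\pa D}\psi\,dy=0$, and by symmetry
$\int_{\pa D^*}\psi\,dy=0$. Subtracting, with both curves oriented
counterclockwise, we get
\begin{equation}\label{slices}
\int_\R\Big(\sum_\zeta s(\zeta)\psi(\zeta)\Big)dy=0,
\end{equation}
where $\zeta$ runs over the points of $\pa D\cup\pa D^*$ at height $y$. For all
but finitely many $y$ there are zero, two or four such points, none of them in
$E$. When there are two or four, the leftmost and the rightmost lie on $\pa W$,
and each contributes $1$. Any other point contributes $1$ if it lies on $\pa W$,
and more than $-1$ if it lies in $W$. So the integrand of (\ref{slices}) is
positive at almost every height which meets $W$, and it is zero at almost every
other height. This is a contradiction.
\end{proof}

We can now finish the proof.

\begin{proof}[Proof of Th.~\ref{main} for M-curves]
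If $C$ is hyperelliptic, then $\nu(C)=0$. If $\nu(C)=0$, then the $A_k$ vanish by
Cor.~\ref{exact}. Suppose finally that the $A_k$ vanish. By Prop.~\ref{sym} we can
choose the conformal map $\varphi$ of $D$ onto the unit disc so that it commutes
with conjugation. Consider
$$G:=\Big(\varphi+\frac1\varphi\Big)\circ h:\ \Om\longrightarrow\mathbf{P}^1 .$$
This map is continuous and sends every oval into $\R\cup\{\infty\}$. By Lemma
\ref{univ} it is meromorphic and injective on $\Om^\circ$. The rule
$G(\s x)=\overline{G(x)}$ extends it to a meromorphic function on $C$, which takes
each non real value at most twice. Hence $C$ is hyperelliptic.
\end{proof}

\section{Final Remarks}

\subsection{Families with torsion Ceresa class}
Consider a family of smooth curves over a connected base, and suppose that
$N\nu=0$ on it for some $N\geq1$. By continuity the locus where $\nu=0$ is open
and closed. So if one fiber is a real plane quartic, then $\nu\neq0$ for every
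fiber, real or not. This applies to the two-parameter family of \cite{D}, which
contains $y^3=x^4+1$. It also applies to all the smooth curves
$y^3=x^4-12x^2+tx-12$, whose Ceresa cycles are torsion by \cite{LS}. For the
latter, non vanishing was proved in \cite{SS}, Prop.~D, under a condition on the
valuations of $t^2-512$.

\subsection{Quartics with four ovals}
For a non-hyperelliptic M-curve of genus three, $N\nu(C)\neq0$ for
$1\leq N\leq12$. Indeed $\beta_0,\beta_1,\beta_2$ span $H^-\otimes\R$. So by Lemma
\ref{emb} the map $(u_0,u_1,u_2)$ embeds $\Om^\circ$ in the interior of the
standard simplex of $\R^3$, and it sends the four ovals to the four vertices. As
in the proof of Prop.~\ref{nonzero}, the image bounds a region with multiplicity
$\pm1$, and both this region and its complement in the simplex have interior
points. Hence $0<|V_{12}|<1/6$. By Lemmas \ref{basic}(1) and \ref{vol} the number
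$V_{12}/2$ represents a value of $\nu(C)$, and its absolute value lies strictly
between $0$ and $1/12$.

\subsection{The remaining cases}
Lemma \ref{emb} holds, with the same proof, for the map of a real curve of any
genus to $T^g$. But the image is a hypersurface only when $g=3$. The arguments of
sections 4 and 5 depend on the planarity of $\Om$. We do not know whether
$\nu(C)=0$ implies that $C$ is hyperelliptic for the other real curves of genus
$g\geq4$, or for curves without a real structure.

\begin{thebibliography}{BLLS}

\bibitem[Be]{Be} A.~Beauville, \emph{A non-hyperelliptic curve with torsion Ceresa
class}, C. R. Math. Acad. Sci. Paris 359 (2021), 871--872.

\bibitem[BLLS]{BLLS} D.~Bisogno, W.~Li, D.~Litt, P.~Srinivasan,
\emph{Group-theoretic Johnson classes and non-hyperelliptic curves with torsion
Ceresa class}, \'Epijournal G\'eom. Alg\'ebrique 7 (2023), Art.~8.

\bibitem[Ce]{Ce} G.~Ceresa, \emph{$C$ is not algebraically equivalent to $C^-$ in
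its Jacobian}, Ann. of Math. 117 (1983), 285--291.

\bibitem[Ch]{Ch} S.~Chaiken, \emph{A combinatorial proof of the all minors matrix
tree theorem}, SIAM J. Algebraic Discrete Methods 3 (1982), 319--329.

\bibitem[D]{D} H.~Deng, \emph{A two-parameter family of genus three curves with
generic Hodge group and torsion Ceresa normal function}, arXiv:2612.39498.

\bibitem[ELS]{ELS} J.~Ellenberg, A.~Logan, P.~Srinivasan, \emph{Certifying
nontriviality of Ceresa classes of curves}, arXiv:2412.02015.

\bibitem[Fo]{Fo} S.~Fomin, \emph{Loop-erased walks and total positivity}, Trans.
Amer. Math. Soc. 353 (2001), 3563--3583.

\bibitem[GH]{GH} B.~Gross, J.~Harris, \emph{Real algebraic curves}, Ann. Sci.
\'Ecole Norm. Sup. 14 (1981), 157--182.

\bibitem[Ha]{Ha} R.~Hain, \emph{The geometry of the mixed Hodge structure on the
fundamental group}, Proc. Sympos. Pure Math. 46, Part 2 (1987), 247--282.

\bibitem[HB]{HB} B.~Harris, \emph{Harmonic volumes}, Acta Math. 150 (1983),
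91--123.

\bibitem[I]{I} V.~Isakov, \emph{Inverse source problems}, Math. Surveys and
Monographs 34, Amer. Math. Soc., 1990.

\bibitem[LS]{LS} J.~Laga, A.~Shnidman, \emph{Vanishing criteria for Ceresa
cycles}, arXiv:2406.03891.

\bibitem[MZ]{MZ} B.~Moonen, Yu.~Zarhin, \emph{Hodge classes on abelian varieties
of low dimension}, Math. Ann. 315 (1999), 711--733.

\bibitem[N]{N} P.~S.~Novikov, \emph{Sur le probl\`eme inverse du potentiel}, Dokl.
Akad. Nauk SSSR 18 (1938), 165--168.

\bibitem[P]{P} M.~Pulte, \emph{The fundamental group of a Riemann surface: mixed
Hodge structures and algebraic cycles}, Duke Math. J. 57 (1988), 721--760.

\bibitem[QZ]{QZ} C.~Qiu, W.~Zhang, \emph{Vanishing results in Chow groups for the
modified diagonal cycles}, arXiv:2209.09736.

\bibitem[SS]{SS} A.~Shnidman, N.~Sweeting, \emph{Nonvanishing of modified diagonal
classes via semistable reduction}, arXiv:2612.00336.

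\bibitem[T]{T} Y.~Tadokoro, \emph{Harmonic volume and its applications},
arXiv:1602.02267.

\end{thebibliography}

\end{document}
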